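\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\OO{\mathcal O}
\def\qq{\mathfrak q}
\def\bs{\bar\sigma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Subvarieties of very general O'Grady manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a hyperk\"ahler manifold deformation equivalent to one of
O'Grady's two examples. We determine the proper absolutely trianalytic
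subvarieties of $X$ of positive dimension; for $X$ very general these are
all its proper analytic subvarieties of positive dimension. In dimension
ten there are none. In dimension six there are exactly $2160$, and each is
a $K3$ surface fixed by an involution of $X$.
\end{abstract}

\maketitle

\section*{Introduction}

A subvariety of a hyperk\"ahler manifold is called trianalytic if it is
analytic for all the complex structures induced by the hyperk\"ahler
structure. A subvariety of an irreducible holomorphic symplectic manifold
$X$ is called absolutely trianalytic if it is trianalytic for every
hyperk\"ahler structure on $X$. By work of Verbitsky (see \cite{V1},
\cite{SV}), all closed analytic subvarieties of a very general deformation
of $X$ are absolutely trianalytic. One would like to list them for each
known deformation type.

For the Hilbert schemes of points on a $K3$ surface, Verbitsky \cite{V3}
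showed that there are only points and the whole manifold. Generalized
Kummer varieties do contain other absolutely trianalytic subvarieties,
which were studied by Kaledin and Verbitsky \cite{KV}, Ginzburg and Kaledin
\cite{GK} and Kurnosov \cite{Ku}. All these arguments use the Hilbert-Chow
morphism to pass to a power of a surface.

The manifolds of dimension ten and six constructed by O'Grady \cite{O1},
\cite{O2} were considered by Soldatenkov and Verbitsky \cite{SV}. They
proved that a proper absolutely trianalytic subvariety of positive
dimension in the tenfold would have as normalization a hyperk\"ahler
manifold of unknown type, of dimension six or eight and with $b_2\ge24$.
For the sixfold they excluded complex tori. The existence question for the
tenfold and the classification for the sixfold were left open.

We solve both problems. A very general deformation of the tenfold has no
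proper subvarieties of positive dimension (Theorem \ref{ten}). A very
general deformation of the sixfold has exactly $2160$ irreducible ones, all
of them smooth $K3$ surfaces (Theorems \ref{six} and \ref{count}).

In section 1 we bound the second Chern class of the normal bundle of a
trianalytic subvariety. For this we contract $c_2(X)$ with the Poisson
bivector of $X$ before restricting to the subvariety. The contracted class
is the one attached to the theta graph by Rozansky and Witten \cite{RW} and
Kapranov \cite{Ka}, and its relation with the norm of the curvature is due
to Hitchin and Sawon \cite{HS}. The bound becomes explicit if $c_2(X)$ is
proportional to the dual of the Beauville-Bogomolov form, which holds for
O'Grady's manifolds by Beckmann and Song \cite{BS}.

In section 2 we treat the tenfold. The bound turns out to be incompatible
with the Riemann-Roch theorem and an inequality of Jiang \cite{J}, whatever
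the deformation type of the subvariety.

In section 3 we treat the sixfold. Fourfolds are excluded with the help of
Guan's results \cite{Gu} on Betti numbers. For a surface the bound has to
be attained, and we deduce that the reflection in the surface extends to an
automorphism of $X$ acting trivially on $H^2(X)$.

These automorphisms were determined by Mongardi and Wandel \cite{MW}, who
also found $K3$ surfaces in their fixed loci. In section 4 we count the
fixed surfaces by a character computation, which does not use a model of
$X$ as a moduli space.

The appendix contains the differential geometry needed to extend the
reflection.

\section{The second Chern class along a trianalytic subvariety}

\subsection*{Notation and conventions}
Dimensions and ranks are complex. Subvarieties are closed, analytic and
irreducible; a subvariety is {\em nontrivial} if it is neither a point nor
the whole manifold. Very general means outside a countable union of proper
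analytic subsets of the deformation space.

Throughout, $X$ is an irreducible holomorphic symplectic manifold (compact
and K\"ahler) of dimension $2n\ge 4$, and $b:=b_2(X)$. We write $q$ for the
Beauville-Bogomolov form, and $\qq\in H^4(X,\Q)$ for the class
$\sum q^{ij}\alpha_i\alpha_j$, where $(\alpha_i)$ is a basis of $H^2(X,\Q)$
and $(q^{ij})$ is the inverse of the matrix $(q(\alpha_i,\alpha_j))$. The
holomorphic symplectic form $\sigma$ is normalized by $q(\sigma,\bs)=1$.
For the basic theory we refer to \cite{Be} and \cite{GHJ}.

A hyperk\"ahler structure $(g,I,J,K)$ on $X$ always has the given complex
structure as $I$. Put $E:=T^{1,0}X$. We extend $g$, $J$ and the curvature
tensor $R$ complex linearly. After rescaling $g$ and rotating $J,K$ we may
assume that $\sigma(x,y)=g(Jx,y)$ for $x,y\in E$.

For $x\in E$ let $x':=J\bar x\in E$, so that $x''=-x$. If $(e_a)$ is a
unitary frame of $E$, so is $(e_a')$, and $\sigma(e_a,e_c')=\delta_{ac}$.
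The tensor $\sum e_a\otimes e_a'$ does not depend on the frame. It is skew
and parallel, hence a holomorphic bivector.

\begin{nota}
Let $Z\subset X$ be an absolutely trianalytic subvariety of positive
dimension, and $f:Y\to X$ its normalization. We allow $Z=X$. By \cite{V2},
$Y$ is smooth, $f$ is an immersion, and every hyperk\"ahler structure on
$X$ induces one on $Y$. Write $\dim Y=2r$. We usually omit $f^*$ from the
notation.

The second fundamental form $B$ of $f$ satisfies
$IJB(u,v)=B(Iu,Jv)=JIB(u,v)$, so it vanishes. Thus $f$ is totally geodesic,
and there is a parallel orthogonal decomposition
$$f^*E=T\oplus N,\qquad T:=T^{1,0}Y.$$
Both summands are stable under $x\mapsto x'$. In particular they have
trivial first Chern form, and $f^*c_2(X)=c_2(Y)+c_2(N)$. The mean value of
a function on $Y$ is denoted by $\av$.
\end{nota}

\subsection*{The Fujiki constant}
The following lemma is due to Soldatenkov and Verbitsky \cite{SV}.

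\begin{lem}\label{fujiki}
There is a constant $c>0$ such that, for all $\alpha_i\in H^2(X,\C)$,
\begin{equation}\label{eq:fujiki}
\int_Y\alpha_1\cdots\alpha_{2r}=c\sum\prod_{\{i,j\}}q(\alpha_i,\alpha_j),
\end{equation}
where the sum is over the partitions of $\{1,\ldots,2r\}$ into pairs. The
map $f^*:H^2(X,\C)\to H^2(Y,\C)$ is injective.
\end{lem}
\begin{proof}
On the span of the three K\"ahler classes of a hyperk\"ahler structure the
ratio $\int_Y\alpha^{2r}/q(\alpha)^r$ is a positive constant. All these
spans contain $\sigma+\bs$, and their union contains an open subset of
$H^2(X,\R)$. Hence the ratio is constant on $H^2(X,\R)$, and
(\ref{eq:fujiki}) follows by polarization. If $f^*\alpha=0$, then
$q(\alpha,\beta)q(\beta)^{r-1}=0$ for all $\beta$, so $\alpha=0$.
\end{proof}

\begin{rem}\label{integer}
Assume that $H^2(X,\Z)$ contains $r$ mutually orthogonal sublattices, each
isomorphic to the hyperbolic plane $U$ or to $E_8(-1)$. Choose in each of
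them two classes with product $1$. Then (\ref{eq:fujiki}) shows that $c$ is
an integer.
\end{rem}

\begin{defn}
For $\gamma\in H^4(Y,\C)$ let
$$m_Y(\gamma):=r\,\frac{\int_Y\gamma\,(\sigma\bs)^{r-1}}
{\int_Y(\sigma\bs)^r}.$$
Taking $Z=X$ defines $m_X$.
\end{defn}

By (\ref{eq:fujiki}) we have $\int_Y(\sigma\bs)^r=c\,r!$ and
$\int_Y\qq\,(\sigma\bs)^{r-1}=c\,(b+2r-2)(r-1)!$. Therefore
\begin{equation}\label{eq:mq}
m_Y(\qq)=b+2r-2,\qquad m_X(\qq)=b+2n-2.
\end{equation}

\subsection*{The tangential and the normal trace}
Fix a hyperk\"ahler structure.

\begin{defn}
Let $P$ be a $(2,2)$-form on $X$, and let $V$ be $T$ or $N$. Define a
function on $Y$ by
$$\tr_VP:=\sum_{a,i}P\big(e_a,e_a',\overline{e_i},\overline{e_i'}\big),$$
where $(e_a)$ is a unitary frame of $V$ and $(e_i)$ is one of $T$. For
$V=T$ this also makes sense for $(2,2)$-forms on $Y$.
\end{defn}

The function $\tr_NP$ is not determined by the pullback of $P$ to $Y$.
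Nevertheless its mean value is a cohomological invariant.

\begin{lem}\label{traces}
If $P$ is closed, then
$$\av(\tr_TP)=4r\,m_Y(P),\qquad \av(\tr_NP)=4r\,\big(m_X(P)-m_Y(P)\big).$$
\end{lem}
\begin{proof}
For a $(2,0)$-form $\varphi$ on $Y$ one has
\begin{equation}\label{eq:wedge}
\varphi\wedge\sigma^{r-1}=\frac1{2r}\sum_i\varphi(e_i,e_i')\,\sigma^r.
\end{equation}
Together with its conjugate this gives
$f^*P\wedge(\sigma\bs)^{r-1}=(2r)^{-2}(\tr_TP)(\sigma\bs)^r$, and hence the
first formula.

Let $\theta:=\sum_aP(e_a,e_a',\cdot\,,\cdot)$, where $(e_a)$ is now a
unitary frame of $E$. This is a $(0,2)$-form on $X$. It is
$\bar\partial$-closed, being the contraction of $P$ with a holomorphic
bivector. As $H^2(X,\OO_X)$ is spanned by $\bs$, we can write
$\theta=\beta\bs+\bar\partial\eta$ with $\beta\in\C$. Pull back to $Y$,
multiply by $\sigma^r\bs^{r-1}$ and integrate. The conjugate of
(\ref{eq:wedge}) yields
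$$\av(\tr_TP+\tr_NP)=2r\beta.$$
The number $\beta$ does not depend on $Z$, and the case $Z=X$ shows that
$\beta=2m_X(P)$. This proves the second formula.
\end{proof}

\subsection*{The curvature}
The endomorphisms $R(u,v)$ commute with $I,J,K$. Equivalently,
$R(Lu,Lv)=R(u,v)$ for $L=I,J,K$. For $x,y,z,w\in E$ put
$$\Phi(x,y,z,w):=g\big(R(x,Jy)z,Jw\big).$$
It is well known that $\Phi$ is totally symmetric. Indeed, $J$-invariance
exchanges $x$ and $y$, the first Bianchi identity exchanges $x$ and $z$,
and the pair symmetry of $R$ exchanges $(x,y)$ and $(z,w)$.

Along $Y$ we denote by $\Phi_{TTNN}$ the restriction of $\Phi$ to
$T\otimes T\otimes N\otimes N$, and similarly for the other components.
Squared norms are sums of squared absolute values in unitary frames. Since
$T$ is parallel along $Y$, we have $\Phi_{TTTN}=0$.

\begin{prop}\label{identity}
We have $m_Y(c_2(N))\ge0$ and
$$m_X(c_2(X))-m_Y(c_2(X))
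=2\,m_Y(c_2(N))+\frac{\av|\Phi_{TNNN}|^2}{8\pi^2r}.$$
\end{prop}
\begin{proof}
Let $F$ be the curvature of $E$, that is $F(u,v)=R(u,v)|_E$. The closed
$(2,2)$-form $P:=\Tr(F\wedge F)$ represents $8\pi^2c_2(X)$. For
$x,y,u,v\in E$,
\begin{equation}\label{eq:P}
P(x,y,\bar u,\bar v)
=2\Tr\big(F(x,\bar v)F(y,\bar u)-F(x,\bar u)F(y,\bar v)\big).
\end{equation}
The two terms contribute equally to $\tr_VP$, as one sees by replacing the
frame $(e_i)$ with $(e_i')$. Moreover
$$F\big(e_a',\overline{e_i'}\big)=F(J\bar e_a,Je_i)=F(\bar e_a,e_i)
=-F(e_a,\bar e_i)^*,$$
where the star denotes the Hermitian adjoint. Hence
$$\tr_VP=4\sum_{a,i}|F(e_a,\bar e_i)|^2=4\,|\Phi_{VTEE}|^2.$$
Since $\Phi$ is symmetric and $\Phi_{TTTN}=0$, we obtain
$$\tr_NP=8\,|\Phi_{TTNN}|^2+4\,|\Phi_{TNNN}|^2.$$
The same computation applies to the curvature $F_N$ of the bundle $N$ on
$Y$, and gives $\tr_T\Tr(F_N\wedge F_N)=4\,|\Phi_{TTNN}|^2$. So
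$8\pi^2r\,m_Y(c_2(N))=\av|\Phi_{TTNN}|^2$. Both statements now follow from
Lemma \ref{traces}.
\end{proof}

\begin{nota}
From now on $m:=m_Y(c_2(Y))$, and $c$ is the constant of Lemma
\ref{fujiki}.
\end{nota}

\begin{cor}\label{bound}
Assume that $c_2(X)=\lambda\qq$ with $\lambda\in\Q$. Then
$$\lambda\,(b+3r-n-2)\le m\le\lambda\,(b+2r-2).$$
If equality holds on the left, then $\Phi_{TNNN}=0$.
\end{cor}
\begin{proof}
By (\ref{eq:mq}), the left hand side in Proposition \ref{identity} equals
$2\lambda(n-r)$. So $0\le m_Y(c_2(N))\le\lambda(n-r)$, and the upper bound
is attained only if $\Phi_{TNNN}=0$. On the other hand
$m=\lambda(b+2r-2)-m_Y(c_2(N))$.
\end{proof}

\subsection*{Riemann-Roch on the normalization}
The reduction to the factors of the Bogomolov decomposition in the next
lemma is taken from \cite{SV}.

\begin{lem}\label{simple}
Assume that $m>0$. Then either $Y$ is irreducible holomorphic symplectic,
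or $Z$ is a union of absolutely trianalytic subvarieties of smaller,
positive dimension.
\end{lem}
\begin{proof}
A finite \'etale cover $Y_1$ of $Y$ is a product of irreducible holomorphic
symplectic manifolds and at most one torus \cite{Be}. Every hyperk\"ahler
structure on $Y_1$ is a product structure. So if there are at least two
factors, the images in $X$ of the slices parallel to one factor are
absolutely trianalytic, and they cover $Z$.

Assume that there is only one factor. It is not a torus, because $m>0$. So
$H^*(Y_1,\OO)$ is generated by $\bs$, which comes from $Y$. Hence
$\chi(\OO_Y)=\chi(\OO_{Y_1})=r+1$, and the cover has degree one.
\end{proof}

We need three facts about an irreducible holomorphic symplectic manifold
$Y$ of dimension $2r$, with Beauville-Bogomolov form $q_Y$.
\begin{enumerate}
\item If $\gamma\in H^{4k}(Y)$ is a polynomial in the Chern classes, then
$\int_Y\gamma\,\alpha^{2r-2k}$ is a constant multiple of
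$q_Y(\alpha)^{r-k}$ (Fujiki's relations, see \cite{GHJ}).
\item As a polynomial in $q_Y(\alpha)$, the integral
$\int_Ye^\alpha\td(Y)^{1/2}$ is a constant times the $r$-th power of a
linear polynomial. This is Nieper-Wi{\ss}kirchen's form \cite{N} of the
formula of Hitchin and Sawon \cite{HS}.
\item One has $\int_Y\td(Y)^{1/2}\le1$. For $r=1$ this is an equality, and
for $r>1$ the strict inequality was proven by Jiang \cite{J}.
\end{enumerate}

\begin{lem}\label{rr}
Assume that $Y$ is irreducible holomorphic symplectic and that $H^2(X,\Z)$
contains $U$. Then
\begin{equation}\label{eq:hs}
\frac{c}{r!}\Big(\frac m{24}\Big)^r=\int_Y\td(Y)^{1/2}\le1,
\end{equation}
\begin{equation}\label{eq:int}
c\,\Big(\frac m{12}+\frac{r-1}2\Big)\in\Z.
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{fujiki}, $q_Y(f^*\alpha)^r$ is proportional to $q(\alpha)^r$.
So $q_Y\circ f^*$ is a nonzero multiple of $q$, and on $H^2(X)$ the facts
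above hold with $q$ in place of $q_Y$. Put $x:=q(\alpha)/2$. Then
$$\int_Y\frac{\alpha^{2r}}{(2r)!}=c\,\frac{x^r}{r!},\qquad
\int_Yc_2(Y)\frac{\alpha^{2r-2}}{(2r-2)!}=cm\,\frac{x^{r-1}}{(r-1)!};$$
the constants are found by taking $\alpha=\sigma+\bs$.

As $\td^{1/2}=1+c_2/24+\cdots$, the two leading coefficients show that the
polynomial in (2) is $c\,(x+m/24)^r/r!$. Setting $x=0$ gives (\ref{eq:hs}).

As $\td=1+c_2/12+\cdots$, we have
$$\int_Ye^\alpha\td(Y)=c\,\frac{x^r}{r!}+\frac{cm}{12}\,
\frac{x^{r-1}}{(r-1)!}+\text{terms of lower degree in }x.$$
By the index theorem this is an integer for every $\alpha\in H^2(X,\Z)$,
and on $U$ the function $x$ takes all integer values. So the $(r-1)$-st
finite difference of this polynomial at $x=0$ is an integer. This is
(\ref{eq:int}).
\end{proof}

\section{The case of the tenfold}

In this section $X$ is deformation equivalent to O'Grady's ten dimensional
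manifold. By \cite{R2} and \cite{BS},
$$H^2(X,\Z)\simeq U^{3}\oplus E_8(-1)^2\oplus A_2(-1),\qquad
c_2(X)=\tfrac32\,\qq.$$
Thus $n=5$, $b=24$ and $\lambda=3/2$.

\begin{thm}\label{ten}
The manifold $X$ has no nontrivial absolutely trianalytic subvariety. If
$X$ is very general, it has no nontrivial subvariety at all.
\end{thm}
\begin{proof}
Suppose that there is a nontrivial absolutely trianalytic subvariety $Z$,
and choose one of minimal dimension $2r$. Then $1\le r\le4$, and $c$ is a
positive integer by Remark \ref{integer}. Corollary \ref{bound} gives the
following estimates.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
r&1&2&3&4\\ \hline
\text{range of }m&[30,36]&[\frac{69}2,39]&[39,42]&[\frac{87}2,45]\\ \hline
\frac1{r!}\big(\frac m{24}\big)^r&\ge\frac54&\ge\frac{529}{512}&
>\frac12&>\frac13
\end{array}$$
By minimality and Lemma \ref{simple}, $Y$ is irreducible holomorphic
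symplectic, so Lemma \ref{rr} applies.

The cases $r=1$ and $r=2$ contradict (\ref{eq:hs}). If $r=3$, then
(\ref{eq:hs}) forces $c=1$, and (\ref{eq:int}) says that $m$ is a multiple
of $12$. If $r=4$, then (\ref{eq:hs}) forces $c\le2$, and (\ref{eq:int})
implies that $m$ is a multiple of $6$. In neither case does the range of
$m$ contain such a number.

The second statement follows, since every subvariety of a very general $X$
is absolutely trianalytic (\cite{V1}, \cite{SV}).
\end{proof}

By Remmert's proper mapping theorem we get the following.

\begin{cor}
If $X$ is very general, every holomorphic map from an irreducible compact
complex space to $X$ is constant or surjective.
\end{cor}

\section{The case of the sixfold}

In this section and the next, $X$ is deformation equivalent to O'Grady's
six dimensional manifold. By \cite{R1} and \cite{BS},
$$H^2(X,\Z)\simeq U^3\oplus\langle-2\rangle^2,\qquad c_2(X)=2\,\qq.$$
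Thus $n=3$, $b=8$ and $\lambda=2$. By Remark \ref{integer}, $c$ is again a
positive integer.

Let $G$ be the group of automorphisms of $X$ acting trivially on
$H^2(X,\Z)$. By \cite{MW} it is isomorphic to $(\Z/2\Z)^8$. An element of
$G$ fixes $\sigma$ and every K\"ahler class, so it preserves every
hyperk\"ahler structure. Hence the components of its fixed locus are
absolutely trianalytic. We prove the converse.

\begin{thm}\label{six}
Every nontrivial absolutely trianalytic subvariety of $X$ is a smooth $K3$
surface, whose normal bundle $N$ has $c_2(N)=8$. It is a connected
component of the fixed locus of exactly one element of $G$.
\end{thm}

We deal with surfaces first (Proposition \ref{surfaces}), and then show that
there are no fourfolds (Proposition \ref{fourfolds}).

\subsection*{The normal bundle of a surface}
Assume that $r=1$, and fix a hyperk\"ahler structure on $X$.

\begin{lem}\label{numerics}
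The surface $Y$ is a $K3$ surface, $c=2$, $c_2(N)=8$ and $\Phi_{TNNN}=0$.
\end{lem}
\begin{proof}
Corollary \ref{bound} gives $12\le m\le16$. So $Y$ is not a torus; hence it
is a $K3$ surface and $m=24/c$. As $c$ is an integer, we get $c=2$ and
$m=12$. This is the case of equality in Corollary \ref{bound}. Finally
$\int_Yc_2(X)=\lambda bc=32$, so $c_2(N)=32-24$.
\end{proof}

\begin{lem}\label{noparallel}
The bundle $N$ has no nonzero parallel section.
\end{lem}
\begin{proof}
Let $\nu$ be a parallel section. Then $\nu'$ is parallel as well, and both
are holomorphic sections of $f^*E$. Pulling back to $Y$ and contracting
with $\nu\wedge\nu'$ defines a map
$$\rho:H^2(X,\Omega^2_X)\to H^2(Y,\OO_Y).$$

For $t_1,t_2\in T$ we have $R(t_1,Jt_2)\nu=0$, that is
$\Phi(t_1,t_2,\nu,\cdot)=0$. Since also $\Phi_{TNNN}=0$ and $\Phi$ is
symmetric, it follows that $\Phi(\nu,t,\cdot\,,\cdot)=0$ for all $t\in T$.
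In other words $F(\nu,\bar u)=0$ for all $u\in T$. By (\ref{eq:P}) this
implies $\rho(c_2(X))=0$, so $\rho(\qq)=0$.

On the other hand, $\qq$ is the sum of $2\sigma\bs$ and of products of two
classes in $H^1(X,\Omega^1_X)$. The image under $\rho$ of such a product is
a sum of products of classes in $H^1(Y,\OO_Y)$, and this group is zero.
Hence $\rho(\qq)=2\sigma(\nu,\nu')\,\bs=2|\nu|^2\,\bs$. Since
$\bs\ne0$ in $H^2(Y,\OO_Y)$, we conclude that $\nu=0$.
\end{proof}

\begin{lem}\label{odd}
For $l$ odd, $\Sym^lN^*$ has no nonzero parallel section.
\end{lem}
\begin{proof}
Let $\Gamma\subset Sp(2)$ be the closure of the holonomy group of $N$. It
is enough to show that $-1\in\Gamma$. The group $\Gamma$ is compact, and it
is connected because $Y$ is simply connected. By Lemma \ref{noparallel} it
fixes no nonzero vector of $\C^4$; in particular it has rank one or two.

If $\Gamma$ has rank two, it contains a maximal torus of $Sp(2)$, and hence
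$-1$. If $\Gamma$ is a quotient of $SU(2)$, then $\C^4$ is irreducible or
the sum of two copies of the standard representation; in both cases
$-1\in SU(2)$ acts as $-1$.

There remains the case $\Gamma\simeq U(1)$, acting with weights
$\pm k_1,\pm k_2$ for some positive integers $k_1,k_2$. Then, as a smooth
bundle, $N\simeq L^{k_1}\oplus L^{-k_1}\oplus L^{k_2}\oplus L^{-k_2}$ for a
complex line bundle $L$. So $8=c_2(N)=-(k_1^2+k_2^2)\,c_1(L)^2$. The
intersection form of $Y$ is even, so $k_1^2+k_2^2$ divides $4$. Therefore
$k_1=k_2=1$, and again $-1\in\Gamma$.
\end{proof}

\subsection*{The reflection}
The next statement holds for any $X$, $Z$ and hyperk\"ahler structure as in
section 1. It is proven in the appendix.

\begin{prop}\label{reflection}
Assume that $Z\ne X$, that $\Phi_{TNNN}=0$, and that $\Sym^lN^*$ has no
nonzero parallel section for $l$ odd. Then $Z$ is a connected component of
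the fixed locus of a holomorphic involution of $X$.
\end{prop}

\begin{prop}\label{surfaces}
Theorem \ref{six} holds for surfaces. In particular $X$ contains only
finitely many absolutely trianalytic surfaces.
\end{prop}
\begin{proof}
By Lemmas \ref{numerics} and \ref{odd} we can apply Proposition
\ref{reflection}. So $Z$ is a component of the fixed locus of an involution
$\iota$. In particular it is smooth, and $Z=Y$. We have $\iota\circ f=f$,
and $f^*$ is injective on $H^2(X,\C)$ by Lemma \ref{fujiki}. Hence
$\iota\in G$.

Any element of $G$ having $Z$ as a fixed component acts as $1$ on $T$ and
as $-1$ on $N$. It is therefore equal to $\iota$, because an isometry is
determined by its differential at a fixed point.
\end{proof}

\subsection*{Fourfolds}

\begin{prop}\label{fourfolds}
The manifold $X$ has no absolutely trianalytic subvariety of dimension
four.
\end{prop}
\begin{proof}
Suppose that $r=2$. Corollary \ref{bound} gives $18\le m\le20$. By
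Proposition \ref{surfaces}, $Z$ is not a union of absolutely trianalytic
surfaces. So $Y$ is irreducible holomorphic symplectic by Lemma
\ref{simple}, and $b_2(Y)\ge8$ by Lemma \ref{fujiki}.

Guan \cite{Gu} proved that an irreducible holomorphic symplectic fourfold
with $b_2\ge8$ has $(b_2,b_3)=(8,0)$ or $(23,0)$. By Salamon's relation
$b_4=46+10b_2-b_3$ (see \cite{S2}), the Euler number $c_4$ of $Y$ is $144$
or $324$. Using $3=\chi(\OO_Y)=(3c_2^2-c_4)/720$ we find
$$\int_Y\td(Y)^{1/2}=\frac{7c_2^2-4c_4}{5760}=\frac78-\frac{c_4}{3456}
\in\Big\{\frac56,\frac{25}{32}\Big\}.$$
By (\ref{eq:hs}), $cm^2$ is $960$ or $900$. As $324\le m^2\le400$, this
gives $2<c<3$. This is impossible, since $c$ is an integer.
\end{proof}

This completes the proof of Theorem \ref{six}.

\section{The number of fixed surfaces}

It remains to count the surfaces fixed by the elements of $G$. We use the
holomorphic Lefschetz formula, as Camere \cite{C} did for symplectic
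involutions of fourfolds, and then the orthogonality relations for the
characters of $G$.

By Mongardi, Rapagnetta and Sacc\`a \cite{MRS}, $X$ has no rational
cohomology in odd degrees, and $b_4(X)=199$. The cup product embeds
$\Sym^2H^2(X,\C)$ in $H^4(X,\C)$ (see \cite{GHJ}). So
$$W:=H^4(X,\C)/\Sym^2H^2(X,\C)$$
is a representation of $G$ of dimension $163$.

\begin{nota}
Let $\iota\in G$, $\iota\ne1$. By Theorem \ref{six} the fixed locus of
$\iota$ is a disjoint union of $K3$ surfaces and points. Write $a(\iota)$
for the number of surfaces and $p(\iota)$ for the number of points.
\end{nota}

\begin{lem}\label{character}
We have $16a(\iota)+p(\iota)=256$, and the trace of $\iota$ on $W$ is
$19+a(\iota)$.
\end{lem}
\begin{proof}
Let $t_{ij}$ be the trace of $\iota$ on $H^j(X,\Omega^i_X)$. By the
holomorphic Lefschetz formula \cite{AS}, the polynomial
$\sum(-1)^jt_{ij}y^i$ is the sum, over the fixed components $S$, of
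$$\int_S\td(S)\,\ch(\Lambda_yT_S^*)\,
\frac{\ch(\Lambda_{-y}N_S^*)}{\ch(\Lambda_1N_S^*)}.$$
Here $N_S$ is the normal bundle and $\Lambda_y:=\sum y^i\Lambda^i$. A point
contributes $(1-y)^6/64$.

For a surface, the Chern roots of $N_S$ are $\pm x_1,\pm x_2$, with
$x_1^2+x_2^2=-c_2(N_S)$. The fraction is
$$\prod_{i=1}^2\frac{(1-y)^2-yx_i^2}{4+x_i^2}
=\frac{(1-y)^4}{16}+\frac{(1-y)^2(1+y)^2}{64}\,c_2(N_S).$$
The class $\td(S)\ch(\Lambda_yT_S^*)$ has constant term $(1+y)^2$ and
integral $2-20y+2y^2$. As $c_2(N_S)=8$, the surface contributes
$$\frac{(1-y)^4(1-10y+y^2)+(1-y)^2(1+y)^4}8
=\frac{(1-y)^6}4+2y^2(1-y)^2.$$

Since $\iota$ fixes $\sigma$, the total for $y=0$ is $4$. This gives the
first statement, and
$$\sum(-1)^jt_{ij}y^i=4(1-y)^6+2a(\iota)\,y^2(1-y)^2.$$
Serre duality and the isomorphisms $\Omega^i_X\simeq\Omega^{6-i}_X$ defined
by $\sigma$ show that $t_{ij}=t_{i,6-j}$. We know that $t_{11}=6$ and
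$t_{20}=1$. So the coefficients of $y$ and $y^2$ give $t_{13}=12$ and
$t_{22}=29+a(\iota)$. The trace on $H^4(X,\C)$ is therefore $55+a(\iota)$,
and the trace on $\Sym^2H^2(X,\C)$ is $36$.
\end{proof}

\begin{thm}\label{count}
Among the $255$ involutions in $G$, there are $135$ whose fixed locus
consists of $16$ disjoint $K3$ surfaces. The fixed locus of each of the
other $120$ consists of $256$ points.

Hence $X$ has exactly $2160$ nontrivial absolutely trianalytic
subvarieties. If $X$ is very general, these $K3$ surfaces are all its
nontrivial subvarieties.
\end{thm}
\begin{proof}
Let $t$ be the character of $W$. Write $\mu_\chi$ for the multiplicity in
$W$ of an irreducible character $\chi$ of $G$, and $\mu$ for that of the
trivial character. By the orthogonality relations,
$$\frac1{256}\sum_{\iota\in G}(t(\iota)-19)(t(\iota)-35)
=\sum_\chi\mu_\chi^2-54\mu+665.$$
The identity contributes $144\cdot128/256=72$ to the left hand side. Using
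Lemma \ref{character} and $\sum\mu_\chi=163$, we can rewrite this equation
as
$$\frac1{256}\sum_{\iota\ne1}a(\iota)\big(16-a(\iota)\big)
+\sum_{\chi\ne1}\mu_\chi(\mu_\chi-1)+(\mu-27)(\mu-28)=0.$$
We have $0\le a(\iota)\le16$ by Lemma \ref{character}, and the
multiplicities are integers. So all the terms are nonnegative, and they all
vanish. Thus $a(\iota)\in\{0,16\}$, the nontrivial characters have
multiplicity at most one, and $\mu\in\{27,28\}$.

To determine $\mu$ we use the Looijenga-Lunts-Verbitsky algebra, the Lie
algebra generated by the Lefschetz operators of classes in $H^2(X,\C)$ and
their duals. It commutes with $G$. It is isomorphic to $\mathfrak{so}(M)$,
where $M=\C\oplus H^2(X,\C)\oplus\C$ is graded in degrees $-2,0,2$. Green,
Kim, Laza and Robles \cite{GKLR} proved that, with the degrees shifted to
be symmetric around zero,
$$H^*(X,\C)\simeq M_{(3)}\oplus\Lambda^3M\oplus M^{\oplus135}\oplus
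\C^{\oplus240},$$
where $M_{(3)}$ is the subalgebra generated by $H^2(X,\C)$. The irreducible
summand $\Lambda^3M$ occurs once, so $G$ acts on it by a character. Its
part in $H^4(X,\C)$ is $\Lambda^2H^2(X,\C)$, which has dimension $28$ and
injects into $W$. So this character has multiplicity at least $28$ in $W$.
It must be the trivial one, and $\mu=28$.

It follows that
$$\sum_{\iota\ne1}a(\iota)=256\cdot28-163-255\cdot19=2160=135\cdot16.$$
Together with Lemma \ref{character} this gives the description of the fixed
loci. The remaining statements follow from Theorem \ref{six}, since every
subvariety of a very general $X$ is absolutely trianalytic.
\end{proof}

\section*{Appendix}

Here we prove Proposition \ref{reflection}, with the notation of section 1.
Let $\tau$ be the automorphism of $f^*TX$ which is $1$ on tangent vectors
and $-1$ on normal vectors. It is a parallel isometry commuting with
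$I,J,K$. We will show that it preserves all covariant derivatives of $R$.
This way of recognizing isometric reflections is classical, see for
instance Chen and Vanhecke \cite{CV}. In our situation the conditions on
the derivatives follow from the condition on $R$, because $Y$ is compact.

We use the formalism of \cite{S1}. Let $H=\C^2$, with basis $h_1,h_2$ and
skew form $\epsilon$ such that $\epsilon(h_1,h_2)=1$. There is a parallel
isomorphism $E\otimes H\simeq TX\otimes\C$, sending $x\otimes h_1$ to $x$
and $x\otimes h_2$ to $Jx$. Under it $I,J,K$ act on $H$ only, and $\tau$
acts on $E$ only. The $2$-forms invariant under $I,J,K$ are those of the
form $\varphi\otimes\epsilon$ with $\varphi\in\Sym^2E^*$. In particular
$R$, viewed as a covariant $4$-tensor, is
$\Phi\otimes\epsilon\otimes\epsilon$.

Let $k\ge1$. Consider a tensor $A(v_1,\ldots,v_k;\,\cdot\,)$ with values in
$\Sym^4E^*\otimes\epsilon\otimes\epsilon$, which is symmetric in the $v_i$
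and satisfies the second Bianchi identity in $v_k$ and the next two
arguments. We claim that
\begin{equation}\label{eq:sym}
A\in\Sym^{k+4}E^*\otimes\Sym^kH^*.
\end{equation}
Apply the Bianchi identity to $x\otimes h$, $y\otimes h$ and
$z\otimes\tilde h$, where $\epsilon(h,\tilde h)\ne0$. One of the three
terms vanishes, and the other two say that
$$A(\ldots,x\otimes h;\,y,z,\ldots)=A(\ldots,y\otimes h;\,x,z,\ldots).$$
So $A$ is symmetric in all its $k+4$ arguments from $E$. Being symmetric in
the $v_i$, it is then also symmetric in its $k$ arguments from $H$. This
proves (\ref{eq:sym}).

Along $Y$ put $D_k:=\nabla^kR-\tau^*\nabla^kR$. For $u$ tangent to $Y$ we
have
\begin{equation}\label{eq:der}
\nabla_uD_k=D_{k+1}(u,\ldots),
\end{equation}
because $\tau$ is parallel and $\tau u=u$. We prove by induction that
$D_k=0$. For $k=0$ this is the vanishing of $\Phi_{TTTN}$ and
$\Phi_{TNNN}$.

Let $k\ge1$, and assume that $D_j=0$ for $j<k$. By the Ricci identity,
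exchanging two derivatives in $\nabla^lR$ changes it by a sum of
contractions of tensors $\nabla^iR\otimes\nabla^jR$ with $i+j=l-2$. For
$l\le k+1$ these are invariant under $\tau$. Hence $D_k$ and $D_{k+1}$ are
symmetric in the derivatives, and (\ref{eq:sym}) applies to both.

By (\ref{eq:der}) for $D_{k-1}$, the tensor $D_k$ vanishes when its first
argument is tangent to $Y$. By (\ref{eq:sym}) it is therefore a section of
$\Sym^{k+4}N^*\otimes\Sym^kH^*$. On this bundle $\tau$ acts as $(-1)^k$,
while $\tau^*D_k=-D_k$ by definition. This settles the case of even $k$.

Let $k$ be odd. For $0\le j\le k$, let $\psi_j$ be the section of
$\Sym^{k+4}N^*$ obtained by evaluating $D_k$ on $h_1^{k-j}h_2^j$. By
(\ref{eq:der}) and the symmetry of $D_{k+1}$ in its arguments from $H$,
$$\nabla_{Jx}\psi_j=\nabla_x\psi_{j+1}\qquad(x\in T,\ 0\le j<k).$$
Let $(e_i)$ be a local unitary frame of $T$. Integration by parts gives
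$$\int_Y\sum_i|\nabla_{e_i}\psi_{j+1}|^2
=\int_Y\sum_i\langle\nabla_{Je_i}\psi_j,\nabla_{e_i}\psi_{j+1}\rangle
=-\int_Y\Big\langle\sum_i\nabla^2_{\bar e_i,Je_i}\psi_j,\psi_{j+1}
\Big\rangle.$$
The tensor $\sum\bar e_i\otimes Je_i$ is the conjugate of
$\sum e_i\otimes e_i'$, so it is skew and of type $(0,2)$. The curvature of
$N$ is of type $(1,1)$, so the last integrand vanishes. Therefore
$\nabla^{1,0}\psi_{j+1}=0$ and $\nabla^{0,1}\psi_j=0$ for $0\le j<k$.

The sum $\sum R(e_i,\bar e_i)$ does not depend on the frame, and it changes
sign when $(e_i)$ is replaced with $(e_i')$; so it is zero. By another
integration by parts, $\nabla^{1,0}\psi$ and $\nabla^{0,1}\psi$ then have
the same $L^2$ norm for every section $\psi$ of $\Sym^{k+4}N^*$. Hence all
the $\psi_j$ are parallel. As $k+4$ is odd, they vanish by assumption. So
$D_k=0$, and the induction is complete.

Now fix $y\in Y$. The metric $g$ is Einstein, hence real analytic
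\cite{DK}, and $X$ is complete and simply connected. On such a manifold, a
linear isometry of a tangent space which preserves all the $\nabla^kR$ is
the differential of a global isometry (\cite{KN}, Chapter VI, \S\S6--7).
Let $\iota$ be the isometry of $X$ fixing $f(y)$ with differential
$\tau_y$. It is an involution because $\tau_y$ is one. It is holomorphic,
because the parallel tensors $\iota^*I$ and $I$ agree at $f(y)$.

The component through $f(y)$ of the fixed locus of $\iota$ is the image of
$df(T_yY)$ under the exponential map of $X$. Since $f$ is totally geodesic
and $Y$ is compact and connected, this image is $f(Y)=Z$. This proves
Proposition \ref{reflection}.

\end{document}
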